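# The mass-critical Schrödinger equation on ℝ with multiplicative space-time white noise: phase transition and critical limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one dimensional quintic Schrödinger equation with $L^2$ data, driven by a multiplicative Itô space-time white noise of strength $\sigma$ mollified at scale $\varepsilon$. The noise and the Wick ordered nonlinearity act in a bounded region. We find a phase transition at $\sigma^2\sim4\pi/\log(1/\varepsilon)$. In the critical window, the solutions converge in law to the unique solution of an explicit singular SPDE, up to the lifetime of that solution. The limit is driven by a new complex white noise, whose intensity is determined by the solution itself. Without the nonlinearity, the limit is global and non-Gaussian, and the variance diverges above the window.

## 1 Introduction

### 1.1 The problem and the main statement

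The purpose of this article is to give a meaning to
$$i\partial_tu+\Delta u=g|u|^4u+\sigma\chi\,u\,\dot W,\qquad x\in\mathbb R,\quad u(0)=u_0\in L^2(\mathbb R),\tag{1.1}$$
when $\dot W$ is a real space-time white noise.

**Assumption 1.1.** The functions $g,\chi,\varphi\in C_c^\infty(\mathbb R)$ are real, with $\int\chi^2=1$. The mollifier $\varphi$ is even and nonnegative, with $\int\varphi=1$. The datum $u_0$ is deterministic.

Let $W$ be a cylindrical Wiener process on $L^2(\mathbb R)$. Put $W_\varepsilon=\varphi_\varepsilon*W$, where $\varphi_\varepsilon=\varepsilon^{-1}\varphi(\cdot/\varepsilon)$. The regularised problem is the Itô equation
$$i\,du_\varepsilon+\Delta u_\varepsilon\,dt=g\,\mathcal N\big(u_\varepsilon;\|\chi u_\varepsilon\|_2^2\big)\,dt+\sigma_\varepsilon\chi u_\varepsilon\,dW_\varepsilon,\qquad u_\varepsilon(0)=u_0,\tag{1.2}$$
where $\mathcal N(z;c)=(|z|^4-6c|z|^2+6c^2)z$ is the Wick ordered quintic.

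Let $\varrho=\varphi*\varphi$ and $V=\log|\cdot|*\chi^2$, and let $\gamma$ be Euler's constant. We measure the strength of the noise by
$$\vartheta_\varepsilon=\log\frac1\varepsilon+\kappa-\frac{4\pi}{\sigma_\varepsilon^2},\qquad\kappa=\log2-\gamma-\int\chi^2V-\iint\varrho(h)\varrho(h')\log|h-h'|\,dh\,dh'.\tag{1.3}$$
The *critical window* is the regime $\vartheta_\varepsilon\to\vartheta\in\mathbb R$.

We next describe the limit. Write $\mathcal S(t)=e^{it\Delta}$ and $B=(B_1+iB_2)/\sqrt2$, where $B_1,B_2$ are independent cylindrical Wiener processes. For $\mathcal W\in\{W_\varepsilon,B\}$ and a progressive process $f$, set
$$Z^\tau(t)=-i\int_0^{(t-\tau)_+}\mathcal S(t-s)\big(f(s)\,d\mathcal W_s\big),\qquad Z=Z^0.\tag{1.4}$$
For $\tau>0$ and compactly supported $f$, the field $Z^\tau$ is smooth in $x$. Fix $p=200$ and a bounded open interval $U$ containing the supports of $g$ and $\chi$. Define
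$$\mathcal X=C_tL^2_x\cap L^6_{t,x}\cap L^2_tH^{1/2}(U),\qquad\ell_\tau=\frac{\log(1/\tau)-\vartheta}{4\pi},\qquad\psi=\frac1{4\pi}\Big(\int\chi^2V-V\Big).$$

**Definition 1.2.** A *local solution of the critical equation* consists of a bounded stopping time $T$, a progressive $I\ge0$ with paths in $L^p(0,T)$, and $u=w+Z$. Here $w$ is adapted with paths in $\mathcal X(0,T)$, and $Z$ is given by (1.4) with $f=\sqrt I\,\chi$ and $\mathcal W=B$. With $u^\tau=w+Z^\tau$, we require
$$i\partial_tw+\Delta w=\lim_{\tau\to0}g\,\mathcal N\big(u^\tau;\|\chi u^\tau\|_2^2-I\psi\big),\qquad w(0)=u_0,\tag{1.5}$$
$$\lim_{\tau\to0}\Big(\|\chi u^\tau(t)\|_2^2-\ell_\tau I(t)\Big)=0.\tag{1.6}$$
Both limits are in probability and in the sense of distributions. The second is taken on $(-\infty,T)$, with both terms extended by zero to $t<0$.

Thus $u$ solves a Wick ordered equation with the *additive* noise $\sqrt{I(t)}\,\chi\,dB$, and (1.6) determines the scalar intensity $I$. This condition resembles the boundary condition of a two dimensional point interaction.

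**Theorem 1.3.** *Let $u_0\in L^2$ and $\vartheta\in\mathbb R$.*

*(i) The critical equation has a pathwise unique maximal solution $(u,I)$. It is adapted to $B$, and its lifetime $T^*$ is almost surely positive. If $\chi u_0\ne0$, then almost surely $\int_0^tI>0$ for all $0<t<T^*$.*

*(ii) Suppose $\vartheta_\varepsilon\to\vartheta$. There are stopping times $T^R_\varepsilon$ and $T^R$, with $T^R\uparrow T^*$ as $R\to\infty$, such that for every large $R$*
$$\Big(T^R_\varepsilon,\ u_\varepsilon(\cdot\wedge T^R_\varepsilon),\ \sigma_\varepsilon^2\|\chi u_\varepsilon\|_2^2\mathbf 1_{[0,T^R_\varepsilon]}\Big)\longrightarrow\Big(T^R,\ u(\cdot\wedge T^R),\ I\mathbf 1_{[0,T^R]}\Big)\tag{1.7}$$
*in law in $\mathbb R\times C(\mathbb R_+,H^{-1})\times L^2(\mathbb R_+)$. The convergence holds jointly with $W$, and the limit is independent of $W$.*

In particular, the limit does not depend on the mollifier. For the next statement, let
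$$G_\vartheta(t)=\int_0^\infty e^{(\vartheta-\gamma)v}\,\frac{t^{v-1}}{\Gamma(v)}\,dv.$$

**Theorem 1.4.** *If $g=0$, then $T^*=\infty$ almost surely. For $\phi\in C_c^\infty$,*
$$\operatorname{Var}\langle u(t),\phi\rangle=4\pi\iint_{0<s<s'<t}\|\chi\mathcal S(s)u_0\|_2^2\;G_\vartheta(s'-s)\;\|\chi\mathcal S(s'-t)\phi\|_2^2\,ds\,ds'.\tag{1.8}$$
*If moreover $\chi u_0\neq0$, the process $u$ is not Gaussian.*

The window is sharp on both sides.

**Theorem 1.5.** *(i) Suppose $\vartheta_\varepsilon\to-\infty$, and let $v\in\mathcal X(0,T)$ solve (1.2) without noise. Then $u_\varepsilon$ exists on $[0,T]$ with probability tending to one, and $u_\varepsilon\to v$ in probability in $C([0,T],H^{-1})$.*

*(ii) Suppose $\vartheta_\varepsilon\to+\infty$, as is the case for any fixed $\sigma>0$. If $g=0$, $\chi u_0\ne0$ and $\chi\phi\ne0$, then $\operatorname{Var}\langle u_\varepsilon(t),\phi\rangle\to\infty$ for every $t>0$.*

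**Remark 1.6.** The Itô product plays the role of a renormalisation. The Stratonovich product conserves mass, and adds the term $-\frac i2\sigma_\varepsilon^2\varepsilon^{-1}\|\varphi\|_2^2\chi^2u_\varepsilon\,dt$ to the right side of (1.2). By mass conservation, the martingale term is then $O(\sigma_\varepsilon)$ as a distribution, so it vanishes if $\sigma_\varepsilon\to0$. If instead $\inf\sigma_\varepsilon>0$ and the nonlinear term stays bounded as a distribution, the equation forces $\chi^2u_\varepsilon\to0$.

**Remark 1.7.** Three limitations should be noted. We do not treat $g\equiv1$. For $g\neq0$ we do not prove that $T^*=\infty$. Above the window, our result concerns only the variance of the linear equation.

### 1.2 Background

The $L^2$ theory with multiplicative noise began with de Bouard and Debussche [dBD] and was extended in [BRZ, Hor]. Fan and Xu [FX] proved global well-posedness for the defocusing quintic equation on $\mathbb R$, and Zhang [Zha] treated the critical powers in higher dimensions. In all these works the noise is a function of $x$. Fan and Xu, whose noise is smooth and spatially decaying, note that space-time white noise is beyond their method.

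For space-time white noise, Gu [Gu] studied the averaged wave function of the linear equation. Deya [Dey] found obstructions to defining the product for a noise that is white in space and fractional in time. Rough *additive* noise is treated in [FOW, DST]. To our knowledge, no random limit had been constructed for a Schrödinger equation with multiplicative space-time white noise, even in the linear case.

The closest analogue is parabolic. The two dimensional stochastic heat equation has a logarithmic critical window [BC], in which Caravenna, Sun and Zygouras constructed the critical stochastic heat flow [CSZ2]. The function $G_\vartheta$ and its link with the Dickman subordinator are due to them [CSZ1]. They ask in [CSZ3] for other critical singular SPDEs with a phase transition. Equation (1.1) is a dispersive example whose critical limit solves a closed equation, even in the presence of a nonlinearity.

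We borrow several ideas. The splitting $u=w+Z$ comes from [Bou, DPD], and Wick ordering by the mass comes from [Bou]. The combination of a spatial cutoff with local smoothing is from [DST]. Switching off the most recent noise is used for the heat equation in [DGu]. New independent noises also appear, through a different mechanism, in [Hai, GT, DGe].

### 1.3 Obstacles in adapting the theory for coloured noise

The kernel $K_t$ of $\mathcal S(t)$ satisfies $|K_t(x)|^2=1/(4\pi t)$. Consequently, $a=\sigma_\varepsilon^2\|\chi u_\varepsilon\|_2^2$ obeys, to leading order, a renewal equation
$$\sigma_\varepsilon^{-2}a(t)\approx\int_\varepsilon^t\frac{a(t-\lambda)}{4\pi\lambda}\,d\lambda+Y(t).$$
In the critical window, the two terms containing $a$ are of order $\log(1/\varepsilon)$ and cancel up to $O(1)$. An estimate that loses any constant factor in them is useless, and this includes the stochastic Strichartz estimates.

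There are two further difficulties. The field $Z$ is not Gaussian, so its Wick powers cannot be handled by hypercontractivity. Also, the limiting noise coefficient $\sqrt I$ is not Lipschitz in $I$.

### 1.4 Overview of construction

We define Wick products by martingale brackets. For the critical equation, and also for (1.2) with $f=\sigma_\varepsilon\chi u_\varepsilon$ and $w=u_\varepsilon-Z$, set
$$y(w,Z)=\|\chi w\|_2^2+2\operatorname{Re}\langle Z,\chi^2w\rangle,\qquad Y=\int\chi^2\,{:}|Z|^2{:}\,dx+y(w,Z),$$
$$\Lambda(t)=2t+\|w\|_{\mathcal X(0,t)}+\|Y\|_{L^p(0,t)}.\tag{1.9}$$
The function $\Lambda$ is continuous and strictly increasing. For $R>1+\|u_0\|_2$, the times $T^R_\varepsilon$ and $T^R$ are those at which it reaches $R$. Define $r$ by $1/r=1/2-1/p$.

**Proposition 1.8.** *Suppose $\vartheta_\varepsilon$ is bounded above. For small $\varepsilon$, the time $T^R_\varepsilon$ is reached within the lifetime of $u_\varepsilon$. Moreover, $f=\sigma_\varepsilon\chi u_\varepsilon\mathbf 1_{[0,T^R_\varepsilon]}$ and $a=\|f\|_2^2$ satisfy*
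$$\|a\|_{L^\infty_\omega L^p_t}+\|f\|_{L^{2p}_{\omega,t}L^r_x}\le C_R.$$
*If $\vartheta_\varepsilon\to-\infty$, the left side tends to zero.*

We then compute the $O(1)$ terms of the renewal equation and pass to the limit.

**Proposition 1.9.** *Suppose $\vartheta_\varepsilon\to\vartheta$. Every sequence $\varepsilon\to0$ has a subsequence along which the left side of (1.7) converges in law, jointly with $W$. The limit is a local solution of the critical equation with $\Lambda(T)=R$, driven by a process $B$ independent of $W$.*

Finally, (1.6) shows that $\sqrt{I(t)}$ is a limit of seminorms of $u$. The triangle inequality then replaces the missing Lipschitz bound, with constant exactly one.

**Proposition 1.10.** *Two local solutions of the critical equation with the same $u_0$ and $B$ agree almost surely on their common interval.*

### Structure of the article

Section 2 collects the deterministic and stochastic estimates. Sections 3, 4 and 5 prove the three propositions in turn. The theorems are deduced in Section 6.

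### Notations

We work on $[0,R]$ and write $\mathbb L^mE=L^m(\Omega\times[0,R],E)$. The spaces $W^{s,m}$ are Bessel potential spaces on $U$, and $\langle v,\phi\rangle=\int v\bar\phi$. We put
$$\delta=\frac1{4p},\qquad k_\tau(\lambda)=\frac{\mathbf 1_{\lambda>\tau}}{4\pi\lambda},\qquad v_\pm(x,h)=v\big(x\pm\tfrac{\varepsilon h}2\big).$$
Functions of time vanish for $t<0$, and intensities vanish after the stopping time under consideration. Constants may depend on $R,g,\chi,\varphi$ and on the assumed bounds for $\vartheta_\varepsilon$, but not on $\varepsilon$ or $\tau$. We abbreviate $\sigma=\sigma_\varepsilon$.

## 2 Preliminaries

### 2.1 The equation for the remainder

Define Hermite polynomials by
$$\sum_{j,k}\frac{\alpha^j\beta^k}{j!k!}\mathcal H_{j,k}(z;c)=e^{\alpha z+\beta\bar z-\alpha\beta c},$$
so that $\mathcal N=\mathcal H_{3,2}$. For a family $\mathbf X=(X_{j,k})_{j\le3,k\le2}$ with $X_{0,0}=1$, let
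$$\|\mathbf X\|=\|X_{1,0}\|_{L^{2p}_tW^{-\delta,2}}+\sum_{j+k\ge1}\|X_{j,k}\|_{L^{40}_tW^{-\delta,40}},$$
$$\mathcal N[w,\mathbf X]=\sum_{j,k,l}\frac{(-1)^l\,3!\,2!}{j!\,k!\,l!\,(3-j-l)!\,(2-k-l)!}\;y(w,X_{1,0})^l\,X_{j,k}\,w^{3-j-l}\,\bar w^{2-k-l}.$$
If $X_{j,k}=\mathcal H_{j,k}(Z;\|\chi Z\|_2^2-e)$ for functions $Z$ and $e$, the generating function gives
$$\mathcal N[w,\mathbf X]=\mathcal N\big(w+Z;\|\chi(w+Z)\|_2^2-e\big).\tag{2.1}$$
We shall use the fractional Leibniz rule and its dual form:
$$\|vX\|_{W^{\pm\delta,m}}\lesssim\|v\|_{W^{\delta,m_1}}\|X\|_{W^{\pm\delta,m_2}},\qquad\tfrac1{m_1}+\tfrac1{m_2}\le\tfrac1m<1.\tag{2.2}$$

**Lemma 2.1.** *If $\|\mathbf X\|<\infty$, the equation*
$$i\partial_tw+\Delta w=g\,\mathcal N[w,\mathbf X],\qquad w(0)=u_0\tag{2.3}$$
*has a unique maximal solution. It extends beyond any $T<R$ up to which its $\mathcal X$ norm is finite. If $(w,\mathbf X)$ and $(w',\mathbf X')$ solve (2.3) on $[0,T]$ and all four norms are at most $A$, then*
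$$\|w-w'\|_{\mathcal X(0,T)}\le C_A\|\mathbf X-\mathbf X'\|.$$

*Proof.* Let $\nu=60/11$. Interpolation gives
$$\mathcal X\subset L^\nu_tW^{1/40,\nu}\cap L^{2p}_tW^{\delta,2}\cap L^{2p}_tL^r_x.\tag{2.4}$$
In particular,
$$\|y(w,Z)\|_{L^p}\lesssim\|w\|_{\mathcal X}^2+\|w\|_{\mathcal X}\|Z\|_{L^{2p}_tW^{-\delta,2}}.\tag{2.5}$$

The Strichartz and local smoothing estimates [Tao, CS] state that $\|\mathcal S(t)u_0\|_{\mathcal X(0,R)}\lesssim\|u_0\|_2$. By duality and the Christ–Kiselev lemma [CK], the Duhamel integral of $gF$ is bounded in $\mathcal X$ by the norm of $F$ in $L^{6/5}_{t,x}+L^{\nu'}_tW^{-\delta,\nu'}$. That lemma applies because both time exponents are less than $2$.

The term $|w|^4w$ lies in $L^{6/5}_{t,x}$. Every other term of $\mathcal N[w,\mathbf X]$ has at most four factors $w$ or $\bar w$, two factors $y$, and one factor $X_{j,k}$. Since
$$\tfrac4\nu+\tfrac2p+\tfrac1{40}+\tfrac1{25}<\tfrac1{\nu'},$$
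(2.2), (2.4) and (2.5) bound such a term in $L^{\nu'}_tW^{-\delta,\nu'}$ on an interval $\mathcal I$ by $C_A|\mathcal I|^{1/25}$. By multilinearity, its Lipschitz constant obeys the same bound.

The usual critical contraction argument therefore works on short intervals where the free solution is small in $L^6_{t,x}$. If the $\mathcal X$ norm is finite up to $T$, then $w(T-)$ exists in $L^2$ and we can restart. For the last claim, divide $[0,T]$ into $C_A$ short intervals on which $w$ and $w'$ are small in $L^6_{t,x}$, and iterate. ∎

For fixed $\varepsilon$, equation (1.2) has a unique maximal solution in $C_tL^2_x\cap L^6_{t,x}$, which continues as long as this norm is finite. This follows from the standard truncated fixed point argument [Hor]. The two additional terms are subcritical: they are locally Lipschitz into $L^1_tL^2_x$, with a positive power of the time. The argument uses the stochastic Strichartz estimate of [BM], which here reads
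$$\|Z\|_{L^2_\omega(C_tL^2_x\cap L^6_{t,x})}\le C_\varepsilon\|f\|_{\mathbb L^2L^2}.\tag{2.6}$$

### 2.2 Brackets of the stochastic convolution

Let $f$ be supported in $\operatorname{supp}\chi$, and put $a=\|f\|_2^2$. For fixed $(t,x)$, the quantity $Z^\tau(t,x)$ is a local martingale in the variable $t-\tau$. We denote brackets in this variable by $[\cdot,\cdot]^\tau$, and omit $\tau$ when it is zero.

For $\mathcal W=B$ we have $[Z,\bar Z]^\tau=k_\tau*a$ and $[Z,Z]^\tau=0$. For $\mathcal W=W_\varepsilon$, multiplying the two kernels gives
$$[Z_+,\bar Z_-]^\tau=\int_\tau^\infty q_{\lambda,h}\,d\lambda,\qquad[Z_+,Z_-]^\tau=\int_\tau^\infty b_{\lambda,h}\,d\lambda,$$
where, with $f$ evaluated at time $t-\lambda$,
$$q_{\lambda,h}(x)=\frac1{4\pi\lambda}\iint\varrho(h')\,e^{i\varepsilon(x-x')(h-h')/(2\lambda)}\,(f_+\bar f_-)(x',h')\,dx'dh',\tag{2.7}$$
$$b_{\lambda,h}(x)=-\int\varrho(h')\,K_{2\lambda}\big(\varepsilon(h-h')\big)\;\mathcal S(\tfrac\lambda2)\big[(f_+f_-)(\cdot,h')\big](x)\,dh'.\tag{2.8}$$
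Write $q_\lambda=q_{\lambda,0}$, $q=[Z,\bar Z]$ and $b=[Z,Z]$. We also set $Q_\lambda=\int\chi^2q_\lambda$ and $Q=\int\chi^2q$.

**Lemma 2.2.** *For $0<\lambda\le R$, with $a$ and $f$ evaluated at time $t-\lambda$,*
$$0\le q_\lambda\le\frac a{4\pi\lambda},\qquad Q_\lambda\lesssim\frac a\varepsilon,\qquad\|q_\lambda-Q_\lambda\|_{W^{\delta,p}}\lesssim\frac a\lambda\min\Big\{\frac\varepsilon\lambda,\Big(\frac\lambda\varepsilon\Big)^\delta\Big\},\tag{2.9}$$
$$\sup_h\|b_{\lambda,h}\|_{W^{\delta,p/2}}\lesssim\lambda^{-1+1/p}\|f\|_r^2.\tag{2.10}$$

*Proof.* By Plancherel's theorem and Galilean invariance,
$$q_\lambda(x)=\big\|\varphi_\varepsilon*(K_\lambda(x-\cdot)f)\big\|_2^2=\frac1{2\pi}\int\hat\varrho(\varepsilon\eta)\,|\mathcal S(\lambda)f(x+2\lambda\eta)|^2d\eta.$$
So $q_\lambda$ is the convolution of $|\mathcal S(\lambda)f|^2$, which has integral $a$, with $(4\pi\lambda)^{-1}\hat\varrho(\varepsilon\,\cdot/2\lambda)$. The latter function lies between $0$ and $1/(4\pi\lambda)$. Its integral is $O(1/\varepsilon)$ and its derivative is $O(\varepsilon/\lambda^2)$. For $\lambda\le\varepsilon$, its $W^{\delta,p}(\mathbb R)$ norm is $O(\lambda^{-1}(\lambda/\varepsilon)^{1/p-\delta})$. These facts give (2.9).

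Applying the dispersive estimate from $L^{r/2}$ to $L^{p/2}$ in (2.8) gives $\|b_{\lambda,h}\|_{p/2}\lesssim\lambda^{-1+2/p}\|f\|_r^2$. Differentiating the kernel gives $\|b_{\lambda,h}\|_{C^1(U)}\lesssim\lambda^{-2}a$. Interpolating between the two yields (2.10). ∎

For $\mathcal W=W_\varepsilon$, the Burkholder inequality and (2.9) now show that, for every $\tau\ge0$,
$$\|Z^\tau\|^2_{\mathbb L^{2p}L^{2p}(U)}\lesssim\|q\|_{\mathbb L^pL^p(U)}\lesssim\log(1/\varepsilon)\,\|a\|_{\mathbb L^p}.\tag{2.11}$$

### 2.3 Wick products

Let $n\le5$. Let each of $Z_1,\dots,Z_n$ be a spatial translate of a field (1.4), or the conjugate of one. The integrands $f_i$ may differ, but the noise is common. Define $H^\tau={:}Z_1^\tau\cdots Z_n^\tau{:}$ as the coefficient of $\alpha_1\cdots\alpha_n$ in
$$\exp\Big(\sum_i\alpha_iZ_i^\tau-\frac12\sum_{i,j}\alpha_i\alpha_j[Z_i,Z_j]^\tau\Big).$$
It is real multilinear in $(f_1,\dots,f_n)$.

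**Lemma 2.3.** *Let $A=\prod_i\|f_i\|_{\mathbb L^{2p}L^r}$. As $\tau\to0$, $H^\tau$ converges to a limit $H$ in $\mathbb L^{2p/n}W^{-\delta,2p/n}$. In this norm,*
$$\|H\|\lesssim A,\qquad\|H-H^\tau\|\lesssim\tau^{\delta/2}A,$$
*uniformly in the translations and in $\mathcal W\in\{W_\varepsilon,B\}$.*

*Proof.* Let $\tau\le1$, $L=1+|\log\tau|$ and $m=2p/n$. For both noises, $[Z_i,\bar Z_i]^\tau\le k_\tau*\|f_i\|_2^2$. The Burkholder, Kunita–Watanabe and Hölder inequalities give
$$\sup_x\|H^\tau(\cdot,x)\|_{\mathbb L^m}\lesssim L^{n/2}A.\tag{2.12}$$

Let $D=H^{\tau'}-H^\tau$ with $\tau/2\le\tau'\le\tau$. By Itô's formula, $dH=\sum_iH_{(i)}\,dZ_i$, where $H_{(i)}$ is the Wick product with $Z_i$ omitted. For a real test function $\phi$, the pairing $\langle D(t),\phi\rangle$ is therefore a sum of stochastic integrals over $\lambda=t-s\in[\tau',\tau]$. Up to translation and conjugation, their integrands are $f_i(t-\lambda)\,\mathcal S(\lambda)\big(\phi H^\lambda_{(i)}(t)\big)$.

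By Hölder's inequality and the dispersive estimate, the $L^2_x$ norm of such an integrand is at most
$$C\lambda^{-\frac12+\frac1p}\,\|f_i(t-\lambda)\|_r\,\|\phi H^\lambda_{(i)}(t)\|_{p'}.$$
Since $\varphi_\varepsilon*$ is a contraction on $L^2$, the Burkholder and Minkowski inequalities, together with (2.12) for $H_{(i)}$, imply
$$\|\langle D,\phi\rangle\|_{\mathbb L^m}\lesssim\tau^{1/p}L^{n/2}A\,\|\phi\|_{p'}.\tag{2.13}$$

Let $\zeta\in C_c^\infty$ equal one on $U$, and let $P_N$, $N\ge1$, be Littlewood–Paley projections. The value $P_N(\zeta D)(x)$ is the pairing of $D$ with a function whose $L^{p'}$ norm is $O(N^{1/p}\langle x\rangle^{-2})$. Hence (2.12) and (2.13) give
$$\|P_N(\zeta D)\|_{\mathbb L^mL^m}\lesssim L^{n/2}A\,\min\{1,(\tau N)^{1/p}\}.$$
Summing against $N^{-\delta}$, we obtain $\|D\|_{\mathbb L^mW^{-\delta,m}}\lesssim\tau^\delta L^{n/2}A$. It remains to sum over dyadic $\tau$. ∎

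For $\mathcal W=W_\varepsilon$, the limit $H$ is the pointwise Wick product at $\tau=0$. Indeed, $H^\tau$ converges to that product in measure, and is uniformly integrable by (2.11). If the norms of the $f_i$ are only finite almost surely, we define $H$ by stopping.

Put $H_{j,k}={:}Z^j\bar Z^k{:}$. Given functions $d$ and $b$, define $\mathbf X$ by
$$\sum_{j,k}\frac{\alpha^j\beta^k}{j!k!}X_{j,k}=e^{\alpha\beta d+\frac12\alpha^2b+\frac12\beta^2\bar b}\sum_{j,k}\frac{\alpha^j\beta^k}{j!k!}H_{j,k}.\tag{2.14}$$
Each term of $X_{j,k}$ is a Wick product of degree $n$ times $l$ factors among $d,b,\bar b$, where $n+2l\le5$. Thus $\frac n{2p}+\frac{2l}p\le\frac1{40}$. By (2.2), *$\mathbf X$ is a locally Lipschitz function of the $H_{j,k}$, in the pathwise norms of Lemma 2.3, and of $d,b\in L^{p/2}_tW^{\delta,p/2}$.*

We use two choices:
$$d=q-Q-\int\chi^2H_{1,1},\qquad b=[Z,Z]\qquad\text{for (1.2)},\tag{2.15}$$
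$$d=I\psi-\int\chi^2H_{1,1},\qquad b=0\qquad\text{for the critical equation}.\tag{2.16}$$
In the first case, $X_{j,k}=\mathcal H_{j,k}(Z;\|\chi Z\|_2^2)$. In the second, $X_{j,k}=\lim_\tau\mathcal H_{j,k}(Z^\tau;\|\chi Z^\tau\|_2^2-I\psi)$. By (2.1), the equation for $w$ is (2.3) in both cases.

### 2.4 The renewal operator

For distributions supported in $t\ge0$, let
$$\mathcal LI=\lim_{\tau\to0}(\ell_\tau I-k_\tau*I).$$
This convolution operator has Laplace symbol $\frac1{4\pi}(\log z+\gamma-\vartheta)$. Its inverse is convolution with $4\pi G_\vartheta$.

For the critical equation, $\|\chi u^\tau\|_2^2=k_\tau*I+Y^\tau$, where $Y^\tau$ is $Y$ with $Z^\tau$ in place of $Z$. By Lemma 2.3, condition (1.6) is therefore equivalent to
$$\mathcal LI=Y,\quad\text{that is,}\quad I=4\pi\,G_\vartheta*Y\qquad\text{on }(-\infty,T).\tag{2.17}$$

For small $\tau$ we can write
$$\mathcal LI+k_\tau*I=\ell_\tau I+\int_0^\tau\big(I-I(\cdot-\lambda)\big)\frac{d\lambda}{4\pi\lambda}.$$
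Let $(\xi_v)$ be the subordinator with Lévy measure $\mathbf 1_{\lambda<\tau}\,d\lambda/(4\pi\lambda)$. Comparing Laplace transforms shows that the operator on the right is inverted by the positive measure
$$\mu_\tau=\int_0^\infty e^{-\ell_\tau v}\operatorname{Law}(\xi_v)\,dv,$$
whose mass is $1/\ell_\tau$. So (2.17) implies
$$I=\mu_\tau*\big(\|\chi u^\tau\|_2^2+Y-Y^\tau\big)\qquad\text{a.e. on }(0,T).\tag{2.18}$$

## 3 Uniform boundedness – proof of Proposition 1.8

Let $t_1$ be a time within the lifetime of $u_\varepsilon$ such that $\Lambda(t_1)\le R$. On $[0,t_1]$, the definition of $Y$ and (2.9) give
$$\sigma^{-2}a=Q+Y\le k_\varepsilon*a+C\varepsilon^{-1}\mathbf 1_{[0,\varepsilon]}*a+|Y|.\tag{3.1}$$
For $1\le z\le1/\varepsilon$, the Laplace transform at $z$ of the total kernel on the right is at most $\frac1{4\pi}\log\frac1{\varepsilon z}+C$. Multiply (3.1) by $e^{-zt}$ and apply Young's inequality. By (1.3), the terms $\log(1/\varepsilon)$ cancel, and
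$$(\log z-\vartheta_\varepsilon-C)\,\|e^{-zt}a\|_{L^p(0,t_1)}\le4\pi R.$$
Fixing $z$ large gives a deterministic bound on $\|a\|_{L^p(0,t_1)}$. This bound tends to zero if $\vartheta_\varepsilon\to-\infty$.

By (2.6), the $C_tL^2_x\cap L^6_{t,x}$ norm of $Z$ is then finite on the whole interval where $\Lambda\le R$. The same holds for $u_\varepsilon=w+Z$. The solution therefore cannot cease to exist before $\Lambda$ reaches $R$.

Finally, (2.4) and (2.11) give
$$\|f\|^2_{\mathbb L^{2p}L^r}\lesssim\sigma^2R^2+\sigma^2\log(1/\varepsilon)\,\|a\|_{\mathbb L^p}.$$
Since $\sigma^2\log(1/\varepsilon)$ is bounded, the proposition follows. ∎

## 4 Convergence in $\varepsilon$ – proof of Proposition 1.9

Write $T_\varepsilon=T^R_\varepsilon\le R/2$. Take $f$ as in Proposition 1.8, and define $Z$ from it on all of $[0,R]$. Lemmas 2.2 and 2.3 then apply with bounds uniform in $\varepsilon$.

### 4.1 The renewal identity

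In this subsection, $O(\cdot)$ refers to the $\mathbb L^p$ norm on $\{t\le T_\varepsilon\}$. For smooth $\Phi(x,h)$ vanishing when $h\notin\operatorname{supp}\varrho$, let $\|\Phi\|$ be its $C^2$ norm on $U\times\mathbb R$. Define
$$F[\Phi]=\iint\Phi\,f_+\bar f_-\,dx\,dh,\qquad J=F[\varrho]=\|\varphi_\varepsilon*f\|_2^2\in[0,a].$$

Put $\Psi=\Phi\chi_+\chi_-$. Expand $u_\varepsilon=w+Z$, and insert (2.7) with the substitution $\alpha=\varepsilon/\lambda$. For $t\le T_\varepsilon$, this gives the exact identity
$$\sigma^{-2}F[\Phi]=\Big(\iint\Psi\Big)\,k_\varepsilon*J+E[\Phi]+Y[\Phi],\tag{4.1}$$
where
$$Y[\Phi]=\iint\Psi\,\big(w_+\bar w_-+w_+\bar Z_-+Z_+\bar w_-+{:}Z_+\bar Z_-{:}\big)\,dx\,dh,$$
$$E[\Phi](t)=\frac1{4\pi}\int_0^\infty F[\Theta_\alpha]\Big(t-\frac\varepsilon\alpha\Big)\frac{d\alpha}\alpha,$$
$$\Theta_\alpha(x',h')=\varrho(h')\iint\Psi(x,h)\big(e^{i\alpha(x-x')(h-h')/2}-\mathbf 1_{\alpha<1}\big)\,dx\,dh.$$

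For $\alpha\ge1$, two integrations by parts bound the $h$ integral by $C\|\Phi\|\langle\alpha(x-x')\rangle^{-2}$. For $\alpha<1$, the last factor is at most $C\alpha$. Hence
$$|F[\Theta_\alpha]|\lesssim\|\Phi\|\min\{\alpha,\alpha^{-1}\}\,a,\tag{4.2}$$
and $E[\Phi]=O(\|\Phi\|)$. Lemma 2.3 and (2.4) give $Y[\Phi]=O(\|\Phi\|)$.

Replacing $\iint\Psi$ by $\iint\Phi\chi^2$ changes it by at most $C\varepsilon\|\Phi\|$. The case $\Phi=\varrho$ of (4.1) is therefore
$$\sigma^{-2}J=k_\varepsilon*J+E[\varrho]+Y[\varrho]+O\big(\varepsilon\log\tfrac1\varepsilon\big).\tag{4.3}$$

The next lemma shows that, asymptotically, the covariance of the forcing depends on the solution only through the scalar $J$.

**Lemma 4.1.** *We have*
$$F[\Phi]=J\iint\Phi\chi^2+O(\sigma^2\|\Phi\|),\qquad a=J+O(\sigma^2),\qquad\sup_{h\in\operatorname{supp}\varrho}\|f_+f_-\|_{\mathbb L^1H^{-1}}\lesssim\sigma^2.$$

*Proof.* For the first claim, eliminate $k_\varepsilon*J$ between (4.1) and (4.3).

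For bounded $x$ and $h$, (2.7) gives
$$\Big|q_{\lambda,h}-\frac{J(t-\lambda)}{4\pi\lambda}\Big|\lesssim\frac\varepsilon{\lambda^2}\,a(t-\lambda).\tag{4.4}$$
Use this for $\lambda>\varepsilon$, and (2.9) for $\lambda\le\varepsilon$. We get $\sigma^{-2}a=Q+Y=k_\varepsilon*J+O(1)$. Comparison with (4.3) proves the second claim.

For the third, write
$$f_+f_-=\sigma^2\chi_+\chi_-\big(w_+w_-+w_+Z_-+Z_+w_-+{:}Z_+Z_-{:}+[Z_+,Z_-]\big),$$
and apply (2.4), Lemma 2.3 and (2.10). ∎

### 4.2 Tightness and the limiting noise

Multiply (4.3) by $J$, which vanishes after $T_\varepsilon$, and integrate in time. With norms in $L^2(\mathbb R)$,
$$\langle J,k_\varepsilon*J\rangle=\int_\varepsilon^R\Big(\|J\|^2-\frac12\|J-J(\cdot-\lambda)\|^2\Big)\frac{d\lambda}{4\pi\lambda}.$$
The divergent terms cancel again, and we obtain
$$\mathbb E\int_\varepsilon^R\|J-J(\cdot-\lambda)\|^2\,\frac{d\lambda}\lambda\lesssim1.$$
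For $\varepsilon<\eta<1$, let $J^\eta=|\log\eta|^{-1}\int_\eta^1J(\cdot-\lambda)\,d\lambda/\lambda$. Jensen's inequality gives $\mathbb E\|J-J^\eta\|^2\lesssim|\log\eta|^{-1}$. The map $J\mapsto J^\eta$ is compact on $L^2(0,R)$. Hence $J$ is tight in $L^2(0,R)$ along any sequence $\varepsilon\to0$.

Let $M_\varepsilon=-i\int_0^\cdot f\,dW_\varepsilon$. Multiplication by $f$ has Hilbert–Schmidt norm $C\|f\|_2$ from $L^2$ to $H^{-3/4}$. Thus
$$\mathbb E\|M_\varepsilon(t)-M_\varepsilon(s)\|^4_{H^{-3/4}}\lesssim|t-s|^{2-2/p},\qquad\mathbb E\sup_t\|Z(t)\|^2_{H^{-3/4}}\lesssim1.\tag{4.5}$$
As $M_\varepsilon$ has fixed compact support, it is tight in $C_tH^{-1}$.

Pass to a subsequence along which $(T_\varepsilon,J,M_\varepsilon,W)\to(T,I,M,W)$ in law. By Skorokhod's theorem we may assume that the convergence is almost sure, on a space that also carries copies of the remaining variables. The limit $I$ is nonnegative, vanishes after $T$, and satisfies $\|I\|_{L^p}\le C_R$.

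For real test functions $\phi,\phi'$, Lemma 4.1 gives
$$\big[\langle M_\varepsilon,\phi\rangle,\overline{\langle M_\varepsilon,\phi'\rangle}\big]_t=\int_0^tF[\varrho\,\phi_+\phi'_-]\,ds\longrightarrow\int_0^tI\,ds\int\chi^2\phi\phi',$$
$$\big[\langle M_\varepsilon,\phi\rangle,\langle M_\varepsilon,\phi'\rangle\big]_t=-\int_0^t\iint\varrho\,\phi_+\phi'_-f_+f_-\longrightarrow0.$$
The cross bracket with $\langle W,\phi'\rangle$ is $-i\int_0^t\int f\phi\,(\varphi_\varepsilon*\phi')$. It tends to zero, because $f/\sigma$ is bounded in $\mathbb L^2H^{-1}$.

The moment bounds allow the martingale identities to pass to the limit. We use the usual augmentation of the filtration generated by $M$, $W$, $\int_0^tI$ and $t\wedge T$, and choose a progressive version of $I$.

Define $dB=i\,dM/(\sqrt I\chi)$ where $I\chi\ne0$, and use an independent complex white noise elsewhere. By Lévy's characterisation, $B$ is a complex cylindrical Wiener process independent of $W$, and
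$$dM=-i\sqrt I\,\chi\,dB.$$

### 4.3 Convergence of the stochastic data

From now on we write $Z_\varepsilon,w_\varepsilon,Y_\varepsilon,\mathbf X_\varepsilon$ for the objects attached to (1.2). We reserve $Z$ and $\mathbf X$ for those built from $(I,B)$ by (1.4) and (2.16). Limits are in probability.

*The stochastic convolution.* Integration by parts gives
$$Z_\varepsilon(t)=M_\varepsilon(t)+i\int_0^t\mathcal S(t-s)\Delta M_\varepsilon(s)\,ds.$$
So $Z_\varepsilon\to Z$ in $C_tH^{-3}$. By interpolation with (4.5), the convergence holds in $C_tH^{-1}$.

*The Wick products.* Fix $\tau>0$. The same integration by parts involves only smooth kernels, and shows that $Z^\tau_\varepsilon\to Z^\tau$ locally uniformly. By (4.4), the bracket $[Z_{\varepsilon,+},\bar Z_{\varepsilon,-}]^\tau$ converges to $k_\tau*I$. By (2.8) and Lemma 4.1, $[Z_{\varepsilon,+},Z_{\varepsilon,-}]^\tau$ tends to zero together with its $x$ derivative. Both limits are locally uniform.

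Since Lemma 2.3 is uniform in $\varepsilon$, we may now let $\tau\to0$. All Wick powers of $Z_\varepsilon$ converge to those of $Z$ in the pathwise norms of that lemma. Likewise ${:}Z_{\varepsilon,+}\bar Z_{\varepsilon,-}{:}\to{:}|Z|^2{:}$ for each $h$. By (2.10), we also get $b\to0$ in $L^{p/2}_tW^{\delta,p/2}$.

*The term $q-Q$.* Fix $\alpha$ and let $\lambda=\varepsilon/\alpha$. Apply Lemma 4.1 to (2.7) and to its $x$ derivative. Since $J\to I$ in $L^{p/2}$, we obtain
$$4\pi\lambda\,q_\lambda(t,x)\longrightarrow I(t)\int\hat\varrho\big(\tfrac\alpha2(x-x')\big)\chi^2(x')\,dx'\qquad\text{in }L^{p/2}_tW^{1,p/2}.$$
The last bound in (2.9) justifies dominated convergence in $d\alpha/\alpha$. Frullani's formula states that
$$\int_0^\infty\big(\hat\varrho(\alpha c)-\hat\varrho(\alpha c')\big)\frac{d\alpha}\alpha=\log|c'/c|.$$
It gives $q-Q\to I\psi$ in $L^{p/2}_tW^{\delta,p/2}$.

Comparing (2.15) with (2.16), we conclude that $\|\mathbf X_\varepsilon-\mathbf X\|\to0$.

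*The term $E[\varrho]$.* In the same way, Lemma 4.1 and (4.2) give, in $L^2_t$,
$$E[\varrho]\longrightarrow\frac I{4\pi}\int_0^\infty\big(\mathbf E\cos(\alpha\Xi)-\mathbf 1_{\alpha<1}\big)\frac{d\alpha}\alpha=\frac I{4\pi}\big(-\gamma-\mathbf E\log|\Xi|\big)=\frac{\kappa}{4\pi}I.\tag{4.6}$$
Here $\Xi=(x-x')(h-h')/2$. Under $\mathbf E$ the four variables are independent, $x,x'$ have density $\chi^2$, and $h,h'$ have density $\varrho$. The exchange of integrals is justified because the partial integrals in $\alpha$ are bounded by $C+|\log|\Xi||$.

### 4.4 Identification of the limit

Pass to a further subsequence along which these limits hold almost surely. Let $w$ be the maximal solution of (2.3) with data $\mathbf X$. It is adapted, since the solution map is causal.

For every $T'<T$ within its lifetime, Lemma 2.1 gives $w_\varepsilon\to w$ in $\mathcal X(0,T')$. Hence $\|w\|_{\mathcal X(0,T')}\le R$, and $w$ extends beyond $T$. A second use of Lemma 2.1, followed by (2.5), gives
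$$\|w_\varepsilon-w\|_{\mathcal X(0,T_\varepsilon)}+\|Y_\varepsilon-Y\|_{L^p(0,T_\varepsilon)}\to0.$$
Thus $\Lambda(T)=R$. Since also $a-J\to0$, the three components of (1.7) converge.

It remains to verify (2.17). Section 4.3 and the continuity of translations in $H^\delta$ show that $Y[\varrho]\to Y$ in $L^1(0,T')$ for each $T'<T$. By (1.3), $\sigma^{-2}=\ell_\varepsilon+\kappa/(4\pi)+o(1)$. Therefore (4.3) and (4.6) yield
$$\ell_\varepsilon J-k_\varepsilon*J\to Y\qquad\text{in }\mathcal D'(-\infty,T).$$
Moving the operator onto the test function shows that the left side tends to $\mathcal LI$. This proves (2.17), and hence (1.6). ∎

## 5 Pathwise uniqueness – proof of Proposition 1.10

Let $(u,I)$ and $(u',I')$ be two local solutions. By stopping, we may assume that they share the time $T\le R$, that the $L^p$ norms of $I,I'$ are at most $R$, and that the $\mathcal X$ norms of $w,w'$ are at most $R$. Put
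$$D=\big(\sqrt I-\sqrt{I'}\big)^2,\qquad\widetilde Y=\int\chi^2\,{:}|Z-Z'|^2{:}\,dx+y(w-w',Z-Z').$$
The field $Z-Z'$ has integrand $(\sqrt I-\sqrt{I'})\chi$. Therefore
$$\|\chi(u^\tau-u'^\tau)\|_2^2=k_\tau*D+\widetilde Y^\tau.\tag{5.1}$$
With $\inf\emptyset=\infty$, define
$$T_0=\inf\{t:\|D\|_{L^p(0,t)}>0\},\qquad T_\eta=\inf\{t:\|D\|_{L^p(0,t)}\ge\eta^2\}.$$

**Lemma 5.1.** *Almost surely, for every $h>0$ and $t\le T\wedge(T_0+h)$,*
$$\ell_h\|D\|_{L^p(0,t)}\le\|\widetilde Y\|_{L^p(0,t)}.$$

*Proof.* Let $\tau\to0$ through dyadic values. By Lemma 2.3 and the Borel–Cantelli lemma, the differences $Y-Y^\tau$, $Y'-Y'^\tau$ and $\widetilde Y-\widetilde Y^\tau$ are almost surely $O(\tau^{\delta/4})$ in $L^p(0,T)$.

Since $\mu_\tau$ is a positive measure, $|v|_s=\big(\mu_\tau*\|\chi v\|_2^2\big)(s)^{1/2}$ is a seminorm for each $s$. By (2.18), $\sqrt{I(s)}-|u^\tau|_s$ is $O(\tau^{\delta/8})$ in $L^{2p}(0,T)$. The same holds for the second solution. The triangle inequality gives
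$$\sqrt{D(s)}\le|u^\tau-u'^\tau|_s+e_\tau(s),\qquad\|e_\tau\|_{L^{2p}(0,T)}=O(\tau^{\delta/8}).$$

On $[0,t]$, the function $D$ is supported in the last $h$ units of time. So only lags at most $h$ contribute to $k_\tau*D$, and $\int_\tau^hk_\tau=\ell_\tau-\ell_h$. Take $L^{2p}(0,t)$ norms, and use (5.1) and the fact that $\mu_\tau$ has mass $1/\ell_\tau$. We get
$$\ell_\tau\Big(\|D\|_{L^p(0,t)}^{1/2}-O(\tau^{\delta/8})\Big)_+^2\le(\ell_\tau-\ell_h)\|D\|_{L^p(0,t)}+\|\widetilde Y^\tau\|_{L^p(0,t)}.$$
The terms $\ell_\tau\|D\|_{L^p(0,t)}$ cancel. Since $\ell_\tau\tau^{\delta/8}\to0$, the lemma follows. ∎

Now stop both solutions at $T_\eta$. The difference of the integrands then has $L^{2p}_tL^r_x$ norm at most $C\eta$, and $\|I-I'\|_{L^p}\le C\eta$.

By multilinearity, Lemma 2.3 and (2.16), the quantities $\|\mathbf X\|$, $\|\mathbf X'\|$ and $\eta^{-1}\|\mathbf X-\mathbf X'\|$ are bounded in probability, uniformly in $\eta\le1$. By Lemma 2.1, so is $\eta^{-1}\|w-w'\|_{\mathcal X(0,T\wedge T_\eta)}$. Lemma 2.3 and (2.5) then show that the family
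$$\Upsilon_\eta=\eta^{-2}\|\widetilde Y\|_{L^p(0,T\wedge T_\eta)}$$
is tight.

Lemma 5.1 at $t=T_\eta$ gives
$$\mathbb P(T_\eta\le T_0+h<\infty)\le\mathbb P(\Upsilon_\eta\ge\ell_h).$$
On $\{T_0<\infty\}$ we have $T_\eta\downarrow T_0$ as $\eta\to0$. Hence
$$\mathbb P(T_0<\infty)\le\sup_{\eta\le1}\mathbb P(\Upsilon_\eta\ge\ell_h).$$
The right side tends to zero as $h\to0$. Thus $I=I'$, so $\mathbf X=\mathbf X'$, and Lemma 2.1 gives $w=w'$. ∎

## 6 Removing the stopping times – proof of the theorems

*Proof of Theorem 1.3.* Fix $R$. Proposition 1.9, applied for instance with $\vartheta_\varepsilon\equiv\vartheta$, gives a weak solution with $\Lambda(T)=R$. By Proposition 1.10, two such solutions driven by the same $B$ agree up to $T\wedge T'$. Since $\Lambda$ is strictly increasing, $T=T'$.

The Yamada–Watanabe theorem, in the general form of [Kur], says that weak existence and pathwise uniqueness imply strong existence and uniqueness in law. So the stopped solution is an adapted function of $B$. Every limit point in Proposition 1.9 consequently has the same law and is independent of $W$. This proves (ii).

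The solutions for different $R$ are consistent, and define $(u,I)$ up to $T^*=\lim T^R$. We have $T^*>0$ because $\Lambda(0)<R$. Any local solution has $\Lambda(T)<\infty$, so it is a restriction of this one.

Finally, suppose $I$ vanishes on some interval $[0,t]$. Then $Z=0$ there, and (2.17) gives $\|\chi w\|_2^2=Y=0$. By continuity, $\chi u_0=0$. ∎

*Proof of Theorem 1.4.* Here $w=\mathcal S(t)u_0$. Fix $t_0$, let $I_R=I\mathbf 1_{[0,T^R]}$, and build $Y_R$ from $w$ and $I_R$. By Lemma 2.3 and (2.5),
$$\mathbb E\int_0^t|Y_R|^p\le C\Big(1+\mathbb E\int_0^tI_R^p\Big),\qquad t\le t_0,$$
where $C$ depends on $t_0$ and $u_0$ but not on $R$. On $[0,t_0]$, the weight $e^{-pzs}$ is an average of the functions $\mathbf 1_{[0,t]}(s)$. The same inequality therefore holds with this weight.

By (2.17), $I_R\le4\pi G_\vartheta*|Y_R|$. Hence
$$\|e^{-zs}I_R\|_{L^p(0,t_0)}\le\frac{4\pi}{\log z+\gamma-\vartheta}\,\|e^{-zs}Y_R\|_{L^p(0,t_0)}.$$
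Taking $z$ large bounds $\mathbb E\int_0^{t_0}(I_R^p+|Y_R|^p)$ uniformly in $R$. So $\Lambda(t_0\wedge T^R)$ is tight, while it equals $R$ on $\{T^R\le t_0\}$. It follows that $T^*=\infty$.

Both $Z$ and ${:}|Z|^2{:}$ are centred, so (2.17) gives
$$\mathbb EI=4\pi\,G_\vartheta*\|\chi\mathcal S(\cdot)u_0\|_2^2.$$
The Itô isometry now yields (1.8).

Suppose $u$ were Gaussian. Then $M(t)=u(t)-u_0-i\int_0^t\Delta u$ would be a continuous Gaussian martingale, and its bracket would be deterministic. Hence $I$ and $Y=\mathcal LI$ would be deterministic.

Let $C^\tau_t$ be the covariance operator of $\chi Z^\tau(t)$. The component of $Y(t)$ in the second Wiener chaos would have variance $\sup_\tau\|C_t^\tau\|_{HS}^2$, which must then vanish. But $\operatorname{Tr}C_t^\tau=k_\tau*I(t)$, so $I=0$. This contradicts Theorem 1.3(i). ∎

*Proof of Theorem 1.5.* (i) Choose
$$R>1+2T+\|v\|_{\mathcal X(0,T)}+\big\|\|\chi v\|_2^2\big\|_{L^p(0,T)}.$$
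By Proposition 1.8 and Lemmas 2.2 and 2.3, all the Wick powers of $Z_\varepsilon$ tend to zero, as do $d$ and $b$ in (2.15). Thus $\|\mathbf X_\varepsilon\|\to0$ in probability. The argument for (4.5) also gives $Z_\varepsilon\to0$ in $C_tH^{-1}$.

The function $v$ solves (2.3) with $\|\mathbf X\|=0$. On $[0,T\wedge T_\varepsilon^R]$, Lemma 2.1 gives $w_\varepsilon-v\to0$ in $\mathcal X$, and then $Y_\varepsilon-\|\chi v\|_2^2\to0$ in $L^p$. By the choice of $R$, we have $\mathbb P(T^R_\varepsilon>T)\to1$, and the claim follows.

(ii) For $g=0$, iterating the Duhamel formula gives the Wiener chaos expansion
$$u_\varepsilon=\sum_n\sigma^nu_\varepsilon^{(n)},$$
in which $u^{(n)}_\varepsilon$ does not depend on $\sigma$. So the mean is $\mathcal S(t)u_0$, and the variance is nondecreasing in $\sigma$.

Fix $\vartheta$. For small $\varepsilon$, the coupling $\sigma_\varepsilon$ exceeds the one for which (1.3) equals $\vartheta$. By Theorems 1.3 and 1.4 and Fatou's lemma, $\liminf\operatorname{Var}\langle u_\varepsilon(t),\phi\rangle$ is at least the right side of (1.8).

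The two norms in (1.8) are positive for $s$ near $0$ and $s'$ near $t$. Since $G_\vartheta\uparrow\infty$ pointwise as $\vartheta\to\infty$, monotone convergence completes the proof. ∎
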